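# The strong Nakayama conjecture for the injective cogenerator in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** The strong Nakayama conjecture predicts that every non-zero finitely generated module $M$ over a finite-dimensional algebra $A$ satisfies $\operatorname{Ext}^i_A(M,A)\neq0$ for some $i\geq0$. It has recently been disproved. We show that in characteristic zero it nevertheless holds for the injective cogenerator $DA$, with no hypothesis on $A$, and that $i$ may be taken to be at most twice the Loewy length. The same follows for every Wakamatsu tilting module. We also deduce the first Tachikawa conjecture, and a bound on the rigidity dimension, for algebras with $\operatorname{Hom}_A(DA,A)=0$. The proof realises $A$ as an idempotent subalgebra of an algebra of finite global dimension, and compares the cyclic tensor powers of bimodules over the two algebras at a large prime.

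## 1. Introduction

The grade of a module $M$ over a finite-dimensional algebra $A$ is
$$\operatorname{grade}M=\inf\{i\geq0:\operatorname{Ext}^i_A(M,A)\neq0\}.$$
The strong Nakayama conjecture, studied by Colby and Fuller [CF] and listed as Conjecture (12) in [ARS], states that every non-zero finitely generated module has finite grade. By an argument of Jans, it holds for $A$ whenever $A^{\mathrm{op}}$ has finite finitistic dimension (see [CF]). However, the finitistic dimension conjecture is now known to fail over $\mathbb C$ [O1], and the strong Nakayama conjecture itself fails over a field of characteristic $2$ [O2]. This leaves open the problem of deciding for which modules it remains true over arbitrary algebras.

A basic case is the injective cogenerator $DA$. The groups
$$\operatorname{Ext}^i_A(DA,A)\cong\operatorname{Ext}^i_{A\otimes A^{\mathrm{op}}}(A,A\otimes A^{\mathrm{op}})$$
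form the cohomology of the inverse dualising complex of $A$, and they control dominant and rigidity dimensions [Mü, CFKKY]. The first Tachikawa conjecture asserts that they vanish for all $i>0$ only if $A$ is self-injective. This is also false, by [O2] together with work of Enomoto and Marczinzik [EM]. The counterexamples obtained in that way have non-zero projective-injective modules, so they do not decide whether the groups can vanish in all degrees, including $i=0$.

Our main result is that in characteristic zero they cannot.

**Theorem 1** (Finiteness of the grade). *Let $A$ be a non-zero finite-dimensional algebra over a field of characteristic zero, with Loewy length $\ell$. Then*

(a) $\operatorname{grade}DA\leq2\ell$,

(b) $\operatorname{grade}DA\leq2\operatorname{gl.dim}\Lambda$ *whenever $A\cong e\Lambda e$ for a finite-dimensional algebra $\Lambda$ and an idempotent $e\in\Lambda$, and*

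(c) *both bounds also hold for the grade of every Wakamatsu tilting $A$-module.*

The bound in (a) is independent of the dimension of $A$ and of its number of simple modules. It is optimal up to a factor of about $2$; see Example 7.1. We are not aware of an earlier proof of finiteness, even without a bound, that applies to all $A$.

The group $\operatorname{Ext}^i_A(DA,A)$ is dual to $\operatorname{Tor}_i^A(DA,DA)$, so Theorem 1 concerns a derived tensor square. We obtain it from the following estimate. Here $\inf$ denotes the least degree in which a complex has non-zero homology.

**Theorem 2.** *Let $\Lambda$ be a finite-dimensional algebra of finite global dimension $d$ over a field of characteristic zero, let $e\in\Lambda$ be an idempotent, and put $A=e\Lambda e$. If $X$ is a finite-dimensional $A$-bimodule with $X\neq[A,X]$, then for all $n\geq1$,*
$$\inf\big(X^{\otimes^{\mathbf L}_An}\big)\leq nd.$$

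**Corollary 1.** *Let $A$ be as in Theorem 1, and suppose that $\operatorname{Hom}_A(DA,A)=0$. Then the first Tachikawa conjecture holds for $A$. Moreover, the endomorphism algebra of every generator-cogenerator has dominant dimension at most $2\ell+1$. In particular, the rigidity dimension of $A$ is at most $2\ell+1$.*

Theorem 1 also yields a bound in sufficiently large characteristic, and for algebras that lift to characteristic zero (Corollary 6.2). We do not settle the case of arbitrary positive characteristic.

Our method is a form of Smith theory. The Hochschild complex of the $p$-th tensor power of a bimodule carries an action of the cyclic group of order $p$, and its Tate homology is related to the Hochschild homology of the bimodule itself. This idea comes from Kaledin's work on the degeneration conjecture [Ka]. It was developed for general bimodules over smooth algebras by Lipshitz and Treumann [LT], and by Lawson [La] using the Tate diagonal of [NS]. Theorem 4.3 below is a degeneration statement of this type. Its proof follows the principle, used by Mathew [Ma], that the sphere spectrum and the integers agree $p$-locally in low degrees, but we use the symmetric group in place of spectra. Recent preprints apply the cyclotomic Frobenius to Calabi–Yau dimensions of smooth proper categories [CY], and cyclic actions to Tor-persistence over commutative rings [TP].

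In our setting the algebra $A$ need not be smooth. We therefore prove degeneration only over $\Lambda$, use the connectivity of tensor powers only over $A$, and compare the two along the inclusion $A\subseteq\Lambda$. The proof does not depend on the results just mentioned.

In Section 2 we define cyclic tensor powers and give one bound for each of the two algebras. In Section 3 we construct a double complex computing their Tate homology, and in Section 4 we show that certain diagonal classes in this complex are non-zero. Theorem 2 is proved in Section 5, and its consequences in Section 6. We close with examples in Section 7.

Throughout, algebras are associative and unital, modules are left modules, and $D$ is duality over the ground field. Complexes are graded homologically, with the Koszul sign rule, and acyclic complexes have $\inf=\infty$. The chain complex of a simplicial module is the unnormalised one unless stated otherwise. We write $[A,X]$ for the span of the elements $ay-ya$ with $a\in A$ and $y\in X$.

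## 2. Cyclic tensor powers

In Sections 2–4 we fix a prime $p$, and write $R=\mathbb Z_p$ and $\otimes=\otimes_R$. The algebras $A,\Lambda$ and their bimodules $X,Y$ are free of finite rank over $R$. Let $G$ be the symmetric group on $p$ letters, and let $C=\langle\sigma\rangle\leq G$ be generated by the $p$-cycle acting as
$$\sigma(a_1\otimes\dots\otimes a_p)=a_p\otimes a_1\otimes\dots\otimes a_{p-1}.$$

For an algebra or dg algebra $E$ and a bimodule $N$, the Hochschild construction is the simplicial object $B_q(E,N)=N\otimes E^{\otimes q}$. Its faces multiply adjacent factors, and the last face sends $(y,a_1,\dots,a_q)$ to $\pm(a_qy,a_1,\dots,a_{q-1})$. If $\sigma$ acts on $E$ by an automorphism, we write $B^\sigma_\bullet(E,N)$ for the variant in which $a_qy$ is replaced by $\sigma(a_q)y$.

**Definition 2.1.** The *cyclic tensor power* of an $A$-bimodule $X$ is
$$Z_\bullet(A,X)=B^\sigma_\bullet(A^{\otimes p},X^{\otimes p}),$$
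with the diagonal action of $C$. We denote its chain complex by $Z(A,X)$.

The action commutes with the simplicial operators, and reordering factors identifies $Z_q(A,X)$ with $B_q(A,X)^{\otimes p}$ as an $RC$-module.

For any $A$-bimodule $M$, put
$$F(M)=M^{\otimes_Ap}/[A,M^{\otimes_Ap}],$$
with $C$ acting by rotation. Let $\mathrm{Bar}_q=A\otimes A^{\otimes q}\otimes A$ be the simplicial bar resolution of $A$.

**Lemma 2.2.** *There is an isomorphism $Z_\bullet(A,X)\cong F(X\otimes_A\mathrm{Bar}_\bullet)$ of simplicial $RC$-modules, where $F$ is applied in each degree.*

*Proof.* For a left module $N$ we have $F(N\otimes A)\cong N^{\otimes p}$, by letting each of the $p$ copies of $A$ act on the cyclically next copy of $N$. Apply this to $N=X\otimes A^{\otimes q}$. The last face of the bar construction then multiplies the final entry of each factor into the next factor, which is the twist by $\sigma$. The other operators act within each factor. ∎

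Write $P=X\otimes_A\mathrm{Bar}$ for the corresponding chain complex. It resolves $X$ by bimodules that are projective on the right, so $P^{\otimes_An}$ represents the $n$-th derived tensor power of $X$.

**Proposition 2.3.** *If $\inf P^{\otimes_An}\geq g\geq0$, then $\inf Z(A,X)\geq\lfloor p/n\rfloor g$.*

*Proof.* Every $P^{\otimes_Am}$ is a complex of projective right modules in non-negative degrees. Hence
$$\inf\big(P^{\otimes_Am}\otimes_AN\big)\geq\inf P^{\otimes_Am}+\inf N$$
for each bounded below complex $N$, and so $\inf P^{\otimes_Ap}\geq\lfloor p/n\rfloor g$.

By Lemma 2.2 and the Eilenberg–Zilber theorem, $Z(A,X)$ is homotopy equivalent to
$$\big(P^{\otimes_A(p-1)}\otimes_AX\big)\otimes_{A\otimes A^{\mathrm{op}}}\mathrm{Bar}.$$
The first factor is quasi-isomorphic to $P^{\otimes_Ap}$, and the second is a complex of projective bimodules in non-negative degrees. The result follows. ∎

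The next bound concerns the strict invariants of $C$.

**Proposition 2.4.** *If $\Lambda$ has projective dimension at most $d$ as a bimodule, then $H_j(Z(\Lambda,Y)^C)=0$ for every $\Lambda$-bimodule $Y$ and all $j>pd$.*

*Proof.* Choose a projective bimodule resolution $Q$ of $\Lambda$ in degrees $0,\dots,d$. Let $Q'_\bullet$ be the associated simplicial bimodule under the Dold–Kan correspondence, so that
$$Q'_q=\bigoplus_{\eta\colon[q]\twoheadrightarrow[k],\ k\leq d}Q_k.$$
The normalised bar resolution is homotopy equivalent to $Q$, so $\mathrm{Bar}_\bullet$ is simplicially homotopy equivalent to $Q'_\bullet$. Any functor applied degreewise preserves simplicial homotopies. By Lemma 2.2, we may therefore replace $Z_\bullet(\Lambda,Y)$ by $Z'_\bullet=F(Y\otimes_\Lambda Q'_\bullet)$, compatibly with the action of $C$.

The module $Z'_q$ is a direct sum indexed by $p$-tuples of surjections $\eta_1,\dots,\eta_p$ as above. Each $\eta_j$ satisfies $\eta_j(i)\neq\eta_j(i+1)$ for at most $d$ values of $i$. If $q>pd$, there is thus an $i$ with $\eta_j(i)=\eta_j(i+1)$ for all $j$, and the corresponding summand lies in the image of the $i$-th degeneracy.

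It follows that the normalised complex of $Z'_\bullet$ vanishes above degree $pd$. Being an intersection of kernels of faces, the normalised complex commutes with taking invariants. ∎

## 3. A Tate complex

Let $T$ be the tensor algebra over $R$ on generators $v_1,\dots,v_p$ of degree $1$, with differential $\partial v_i=1$. It is an acyclic dg algebra, on which $G$ acts by permuting the generators. We have $T_0=R$, and $C$ acts freely on the words of any positive length.

Since $C$ is a Sylow $p$-subgroup of $G$, an $RG$-lattice that is free over $RC$ is projective. Thus $T$ and its tensor powers satisfy the hypotheses of the next lemma. We refer to [Br, Ch. VI] for Tate cohomology $\widehat H^*$.

**Lemma 3.1.** *Let $H$ be $C$ or $G$. Let $U$ be an acyclic complex of $RH$-lattices in non-negative degrees, with $U_0=R$ trivial and $U_s$ projective for $s>0$. For every $RH$-lattice $L$ and $s\geq0$,*
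$$H_s\big((L\otimes U)^H\big)\cong\widehat H^{-s}(H,L).$$

*Proof.* The positive part of $U$ is a shifted projective resolution of $R$. For $s>0$ the norm identifies $(L\otimes U_s)_H$ with $(L\otimes U_s)^H$. The homology is therefore $H_{s-1}(H,L)$ for $s\geq2$. In degrees $1$ and $0$ it is the kernel and the cokernel of the norm $L_H\to L^H$. ∎

We use two standard calculations. First, $\widehat H^{-s}(C,R)$ is $\mathbb F_p$ for even $s$ and zero for odd $s$. Second, $\widehat H^0(G,R)=\mathbb F_p$ and
$$\widehat H^{-s}(G,R)=0\qquad\text{for }0<s<2p-2.\tag{3.1}$$
Indeed, Tate cohomology of $G$ with these coefficients is the part of that of $C$ fixed by the normaliser, and $\mathbb F_p^\times$ acts on $\widehat H^{2j}(C,R)$ through its $j$-th power.

If $M$ is a free $R$-module with finite basis $(m_i)$, then
$$M^{\otimes p}=\bigoplus_iR\,m_i^{\otimes p}\ \oplus\ L',\tag{3.2}$$
where $L'$ is spanned by the non-constant words. This is a decomposition of $RG$-modules, and $L'$ is free over $RC$.

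**Lemma 3.2.** *Let $\Theta(M)=(M^{\otimes p}\otimes T)^G$. The rule $m\mapsto[m^{\otimes p}]$ induces a linear isomorphism $M/pM\to H_0\Theta(M)$, and $H_s\Theta(M)=0$ for $0<s<2p-2$.*

*Proof.* The summand $L'$ is projective, so has no Tate cohomology. The vanishing now follows from Lemma 3.1, (3.1) and (3.2). For $m=\sum r_im_i$, the element $m^{\otimes p}$ equals $\sum r_i^pm_i^{\otimes p}$ plus an invariant element of $L'$. Since $r_i^p\equiv r_i\pmod p$, the first statement follows as well. ∎

**Definition 3.3.** With $C$ acting diagonally on all factors, let
$$W(A,X)=\big(B^\sigma(A^{\otimes p}\otimes T,\ X^{\otimes p}\otimes T)\otimes T\big)^C,$$
where we take the total complex of the Hochschild construction.

Put $U_\bullet=B^\sigma_\bullet(T,T)\otimes T$, so that $U_q=T^{\otimes(q+2)}$, and let $U_{q,s}$ be its part of internal degree $s$. Then $W(A,X)$ is the total complex of a first quadrant double complex with terms
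$$W_{q,s}=(Z_q(A,X)\otimes U_{q,s})^C.$$
The simplicial module $U_{\bullet,0}$ is constant with value $R$. Hence the row $s=0$ is the subcomplex $Z(A,X)^C$. For $s>0$, each $U_{q,s}$ is free over $RC$.

These complexes involve only face maps. They are therefore functorial for multiplicative linear maps $A\to\Lambda$, not necessarily unital, together with compatible maps $X\to Y$.

**Proposition 3.4.** *The map $H_j(Z(A,X)^C)\to H_j(W(A,X))$ is surjective for all $j\leq\inf Z(A,X)$.*

*Proof.* Write $Z=Z(A,X)$. For $s>0$, row $s$ is the chain complex of $(Z_\bullet\otimes U_{\bullet,s})^C$. The Eilenberg–Zilber maps and homotopies are natural, and so are $C$-equivariant. This row is thus homotopy equivalent to
$$(Z\otimes U_{*,s})^C\cong Z\otimes_{RC}U_{*,s},$$
where the isomorphism is given by the norm.

Since $U_{*,s}$ is a complex of free $RC$-modules in non-negative degrees, the row has no homology in degrees $q<\inf Z$. The quotient $W(A,X)/Z^C$ consists of the rows $s\geq1$, so it has no homology in total degrees at most $\inf Z$. ∎

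## 4. Non-vanishing of diagonal classes

If $y\in Y$ and $t\in T^C$ is a cycle, then $y^{\otimes p}\otimes1\otimes t$ is a cycle in column $0$ of $W(\Lambda,Y)$. Our aim is to show that such cycles are not boundaries. Since $y\mapsto y^{\otimes p}$ is not additive, we first replace $\Lambda$ and $Y$ by dg models on which it is represented by a chain map.

**Definition 4.1.** For a free $R$-module $M$ of finite rank, let
$$\widetilde M=\Theta(M)\times_{M/pM}M,$$
using the augmentation of $\Theta(M)$ from Lemma 3.2. Explicitly, $\widetilde M_s=\Theta(M)_s$ for $s>0$, and
$$\widetilde M_0=\{(\gamma,m)\in\Theta(M)_0\oplus M:[\gamma]=[m^{\otimes p}]\}.$$
Write $\iota\colon\widetilde M\to M^{\otimes p}\otimes T$ and $\varepsilon\colon\widetilde M\to M$ for the projections, and put $\widetilde m=(m^{\otimes p},m)$.

The map $m\mapsto m^{\otimes p}$ is multiplicative. Thus $\widetilde\Lambda$ is a dg algebra, $\widetilde Y$ is a dg bimodule over it, and both $\iota$ and $\varepsilon$ respect these structures.

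**Lemma 4.2.** *The map $\varepsilon$ induces isomorphisms*
$$H_j\big(B(\widetilde\Lambda,\widetilde Y)\big)\cong HH_j(\Lambda,Y)\qquad\text{for }j<2p-2.$$
*It also identifies $H_0$ of the column $B_q(\widetilde\Lambda,\widetilde Y)$ with $B_q(\Lambda,Y)$.*

*Proof.* By Lemma 3.2, $\widetilde M$ is a complex of free $R$-modules with $H_0=M$ and no other homology below degree $2p-2$. As $R$ is a principal ideal domain, it is homotopy equivalent to the direct sum of $M$ and a complex of free modules in degrees at least $2p-2$.

The same holds for tensor products of such complexes. The kernel of the surjection induced by $\varepsilon$ therefore has no homology below degree $2p-2$ in any column, and hence none in total degrees below $2p-2$. ∎

**Theorem 4.3.** *Suppose that $\mathcal H=HH_*(\Lambda,Y)$ is free over $R$ and concentrated in degrees less than $2p-2$. Let $y\in Y$ have non-zero class in $\mathcal H_0/p\mathcal H_0$, and let $t\in T^C$ be a cycle with non-zero homology class. Then $y^{\otimes p}\otimes1\otimes t$ has non-zero class in $H_*(W(\Lambda,Y))$.*

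*Proof.* The image of $\iota$ is fixed by $\sigma$, so $\iota$ carries the untwisted last face to the twisted one. We obtain a chain map
$$\mu\colon B(\widetilde\Lambda,\widetilde Y)\otimes T^C\longrightarrow W(\Lambda,Y),\qquad b\otimes t\mapsto\iota(b)\otimes t,$$
which preserves the Hochschild degree $q$.

Consider the spectral sequence of $W(\Lambda,Y)$ for the filtration by columns, with
$$E^1_{q,s}=H_s\big((Z_q\otimes U_q)^C\big).$$
Abbreviate $B_q=B_q(\Lambda,Y)$. By the last statement of Lemma 4.2, $\mu$ induces maps
$$B_q\otimes H_s(T^C)\longrightarrow E^1_{q,s},\tag{4.1}$$
under which the Hochschild differential corresponds to $d^1$.

We claim that (4.1) is an isomorphism. Choose bases of $\Lambda$ and $Y$, and give $B_q$ the product basis. A basis element $b=y_0\otimes a_1\otimes\dots\otimes a_q$ lifts to $\widetilde y_0\otimes\widetilde a_1\otimes\dots\otimes\widetilde a_q$. Hence (4.1) sends $b\otimes[t]$ to the class of
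$$b^{\otimes p}\otimes1^{\otimes(q+1)}\otimes t.$$
Now apply (3.2) to $Z_q=B_q^{\otimes p}$. The summand $L'$ contributes nothing to homology, by Lemma 3.1. Each summand $Rb^{\otimes p}$ contributes $H_s(U_q^C)$.

The inclusion $T\to U_q$ of the last factor is split in each degree. Its cokernel is a bounded below acyclic complex of free $RC$-modules, and so is contractible. The inclusion therefore induces $H_s(T^C)\cong H_s(U_q^C)$, which proves the claim. Since $\mathcal H$ is free, we conclude that
$$E^2_{q,s}\cong\mathcal H_q\otimes H_s(T^C).$$

Choose a homogeneous basis $(h_\alpha)$ of $\mathcal H$. By Lemma 4.2, each $h_\alpha$ is represented by a cycle $z_\alpha$ of $B(\widetilde\Lambda,\widetilde Y)$. Give $\mathcal H$ the zero differential, and define a chain map
$$\psi\colon\mathcal H\otimes T^C\longrightarrow W(\Lambda,Y),\qquad h_\alpha\otimes t\mapsto\mu(z_\alpha\otimes t).$$

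If $h_\alpha$ has degree $q$, then $z_\alpha$ lies in columns at most $q$. Its component in column $q$ has internal degree $0$, and maps under $\varepsilon$ to a Hochschild cycle representing $h_\alpha$. Thus $\psi$ is filtered when the source is filtered by the degree in $\mathcal H$, and it induces the isomorphism above on $E^2$. Both spectral sequences lie in the first quadrant, so $\psi$ is a quasi-isomorphism.

Finally, $y^{\otimes p}\otimes1\otimes t=\mu(\widetilde y\otimes t)$. By Lemma 4.2 in degree $0$, this cycle is homologous to $\psi([y]\otimes t)$. Each non-zero group $H_s(T^C)$ is $\mathbb F_p$, so $[y]\otimes[t]\neq0$. ∎

We can now compare the two algebras. Write $\Lambda^*=\operatorname{Hom}_R(\Lambda,R)$, with bimodule structure $(afb)(\lambda)=f(b\lambda a)$.

**Corollary 4.4.** *Suppose that $\Lambda$ has bimodule projective dimension at most $d<2p-2$, and that $HH_*(\Lambda,\Lambda^*)$ is free over $R$. Let $A=e\Lambda e$ for an idempotent $e$, and let $X$ be an $A$-bimodule. If there are $x\in X$ and a linear map $\tau\colon X\to R$ with $\tau([A,X])=0$ and $\tau(x)=1$, then*
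$$\inf Z(A,X)\leq pd+1.$$

*Proof.* Define $\varphi\colon X\to\Lambda^*$ by $\varphi(y)(\lambda)=\tau(e\lambda e\,y)$. For $a,b\in A$ we have
$$\varphi(ayb)(\lambda)=\tau(e\lambda e\,ayb)=\tau(b\,e\lambda e\,ay)=\varphi(y)(b\lambda a).$$
So $\varphi$ is compatible with the inclusion $A\subseteq\Lambda$, and we obtain a commutative square
$$\begin{array}{ccc}Z(A,X)^C&\longrightarrow&W(A,X)\\ \downarrow&&\downarrow\\ Z(\Lambda,\Lambda^*)^C&\longrightarrow&W(\Lambda,\Lambda^*).\end{array}$$
Evaluation at $1$ vanishes on $[\Lambda,\Lambda^*]$ and sends $\varphi(x)$ to $1$. Hence the class of $\varphi(x)$ in $HH_0(\Lambda,\Lambda^*)$ is not divisible by $p$.

Suppose that $\inf Z(A,X)\geq pd+2$, and let $s\in\{pd+1,pd+2\}$ be even. By Lemma 3.1, there is a cycle $t\in T^C$ of degree $s$ with non-zero class. By Proposition 3.4, the class of $x^{\otimes p}\otimes1\otimes t$ comes from $H_s(Z(A,X)^C)$. Its image in $H_s(W(\Lambda,\Lambda^*))$ therefore comes from $H_s(Z(\Lambda,\Lambda^*)^C)$, which is zero by Proposition 2.4.

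But this image is the class of $\varphi(x)^{\otimes p}\otimes1\otimes t$, which is non-zero by Theorem 4.3. ∎

## 5. Passage to characteristic zero

Let $K$ be a field of characteristic zero.

**Lemma 5.1.** *If $S\subseteq K$ is a finitely generated subring, there is a ring homomorphism $S\to\mathbb Z_p$ for infinitely many primes $p$.*

*Proof.* By the Nullstellensatz, $S$ maps to a number field. Its image lies in $\mathbb Z[\theta,1/m]$ for some algebraic integer $\theta$ and some $m\geq1$. The minimal polynomial of $\theta$ has a root modulo infinitely many primes. Excluding the primes dividing $m$ or the discriminant, such a root lifts to $\mathbb Z_p$ by Hensel's lemma. ∎

*Proof of Theorem 2.* Suppose that $\inf X^{\otimes^{\mathbf L}_An}\geq g$ for an integer $g>nd$. Choose $x\in X$ and a linear form $\tau$ vanishing on $[A,X]$ with $\tau(x)=1$. Since $K$ is perfect, the projective dimension of $\Lambda$ as a bimodule equals its global dimension $d$ [Ei].

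Choose a basis of $X$, and a basis of $\Lambda$ adapted to its decomposition by $e$ and $1-e$. All of $\Lambda,e,X,x,\tau$ are then defined over a finitely generated subring $S\subseteq K$. This gives models $\Lambda_S$, $A_S=e\Lambda_Se$ and $X_S$, free of finite rank over $S$. After adjoining finitely many elements of $K$ to $S$, we can arrange the following.

1. The bimodule $\Lambda_S$ has a resolution of length at most $d$ by finitely generated projective bimodules.
2. The modules $HH_q(\Lambda_S,\Lambda_S^*)$ are free over $S$.
3. The complex $(X_S\otimes_{A_S}\mathrm{Bar})^{\otimes_{A_S}n}$ is exact in degrees less than $g$.

For (1), take such a resolution over $K$, adjoin the coefficients of its maps and idempotent matrices, and invert an element killing the remaining homology. For (2), apply generic freeness to the finitely many degrees $q\leq d$. For (3), the complex consists of free $S$-modules of finite rank. Its homology in each of the finitely many degrees concerned is finitely generated and torsion, so is killed by inverting one element.

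All three properties survive arbitrary base change. Indeed, the augmented resolution in (1) is split over $S$, the Hochschild complex in (2) splits because its homology is free, and the complex in (3) is split exact in the stated range.

Now base change along $S\to R=\mathbb Z_p$, for a prime given by Lemma 5.1 with $2p-2>d$. Proposition 2.3 and Corollary 4.4 yield
$$\lfloor p/n\rfloor g\leq\inf Z(A_R,X_R)\leq pd+1.$$
This holds for infinitely many $p$. Dividing by $p$ and passing to the limit gives $g/n\leq d$, a contradiction. ∎

## 6. The homological conjectures

We use the following theorem of Auslander [Au]. If $A$ has radical $J$ and Loewy length $\ell$, then
$$\Lambda=\operatorname{End}_A\Big(\bigoplus_{i=1}^{\ell}A/J^i\Big)^{\mathrm{op}}$$
has global dimension at most $\ell$. Projection onto the summand $A/J^\ell=A$ is an idempotent $e$ with $e\Lambda e\cong A$.

*Proof of Theorem 1(a) and (b).* Evaluation at $1$ is a non-zero linear form on $DA$ vanishing on $[A,DA]$. If $A\cong e\Lambda e$ with $\operatorname{gl.dim}\Lambda=d<\infty$, then Theorem 2 with $n=2$ gives
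$$0\neq\operatorname{Tor}^A_i(DA,DA)\cong D\operatorname{Ext}^i_A(DA,A)$$
for some $i\leq2d$. This proves (b), and (a) follows from Auslander's theorem. ∎

**Definition 6.1** ([Wa]). A finitely generated $A$-module $N$, with $\Gamma=\operatorname{End}_A(N)$, is *Wakamatsu tilting* if the natural map $A\to\operatorname{End}_\Gamma(N)$ is bijective and $\operatorname{Ext}^i_A(N,N)=0=\operatorname{Ext}^i_\Gamma(N,N)$ for all $i>0$.

*Proof of Theorem 1(c).* The group $\operatorname{Tor}^\Gamma_i(DN,N)$ is dual to $\operatorname{Ext}^i_\Gamma(N,N)$. It is therefore $DA$ for $i=0$, and zero otherwise. Tensoring a projective resolution of $DN$ with $N$ gives an exact sequence
$$\cdots\to N_1\to N_0\to DA\to0$$
with each $N_j\in\operatorname{add}N$. Dimension shifting shows that if $\operatorname{Ext}^i_A(N,A)=0$ for all $i\leq m$, then the same holds for $DA$. Thus $\operatorname{grade}N\leq\operatorname{grade}DA$. ∎

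*Proof of Corollary 1.* By Theorem 1 and the hypothesis, $\operatorname{Ext}^i_A(DA,A)\neq0$ for some $1\leq i\leq2\ell$. So $A$ is not a counterexample to the first Tachikawa conjecture.

For a generator-cogenerator $M$, Müller's formula [Mü, Lem. 3] states that
$$\operatorname{dom.dim}\operatorname{End}_A(M)=1+\inf\{j\geq1:\operatorname{Ext}^j_A(M,M)\neq0\}.$$
Both $A$ and $DA$ lie in $\operatorname{add}M$, so the right-hand side is at most $2\ell+1$. The rigidity dimension is by definition the supremum of these dominant dimensions, taken over those $M$ whose endomorphism algebra has finite global dimension [CFKKY]. ∎

**Corollary 6.2.** *Let $A$ be an algebra of dimension $m\geq1$ over a field of characteristic $p>0$. Then $\operatorname{grade}DA\leq2m$ in each of the following cases:*

(a) *$p$ exceeds a constant depending only on $m$;*

(b) *$A$ is the special fibre of an algebra that is free over a discrete valuation ring of characteristic zero.*

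*Proof.* Algebra structures on a free module of rank $m$ form a scheme of finite type over $\mathbb Z$. The bar complex computing $\operatorname{Tor}^A_*(DA,DA)$ is a complex of vector bundles on this scheme. Hence the locus $\mathcal U$ where its fibres are exact in all degrees at most $2m$ is open.

The Loewy length is at most $m$, so by Theorem 1 the locus $\mathcal U$ has no points of characteristic zero. Being of finite type, it lies over finitely many primes, which proves (a). In case (b), if the special fibre lay in $\mathcal U$, then so would the generic fibre. ∎

**Remark 6.3.** Our argument uses models over $\mathbb Z_p$ for arbitrarily large $p$. We do not know whether $DA$ has finite grade for every finite-dimensional algebra of positive characteristic.

## 7. Examples

**Example 7.1.** Let $A_1$ be the path algebra of the Kronecker quiver. It is hereditary and has no non-zero projective-injective module, so $\operatorname{Ext}^*_{A_1}(DA_1,A_1)$ is non-zero exactly in degree $1$. By the Künneth formula, $A=A_1^{\otimes_Km}$ has $\operatorname{grade}DA=m$. Its Loewy length is $m+1$. Thus the bound $2\ell$ in Theorem 1 cannot be replaced by anything smaller than $\ell-1$.

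**Example 7.2.** Let $A$ be the path algebra of a quiver with two vertices and one arrow between them, and let $X$ be its radical. Then $X$ is projective as a left module and $X\otimes_AX=0$, so its derived tensor square vanishes. Here $X=[A,X]$, which shows that the hypothesis on $X$ in Theorem 2 is needed.

**Example 7.3.** Finite-dimensionality is also needed, as an example of the kind studied by Dwyer and Palmieri [DP] shows. Let
$$A=K[x_1,x_2,\dots]/(x_1^2,x_2^2,\dots),$$
let $A_m$ be the corresponding algebra on $x_1,\dots,x_m$, and let $X=\bigcup_mDA_m$. Then $X$ is the graded dual of $A$ for the grading $\deg x_i=i$, and $[A,X]=0$.

The module $X$ is flat over each subalgebra $A_m$, and hence over $A$. For $m$ sufficiently large, any given element of $X$ is both divisible by $x_m$ and killed by $x_m$. Therefore $X\otimes^{\mathbf L}_AX=X\otimes_AX=0$.
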